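\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Muskat problem with Lipschitz data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Muskat equation is not locally solvable for all Lipschitz data. In every dimension there is an open set of such data for which no weak solution is a graph at any small positive time. In the other direction, we construct solutions whenever the datum is close, at each small scale, to functions whose slopes lie in an explicit admissible set. For one-dimensional interfaces this gives global solutions for slopes below $2.9845\ldots$, which is the exact threshold of the maximum principle for the slope. The previous bound was $1$.
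\end{abstract}

\maketitle

\section{Introduction}
The Muskat problem \cite{Mus} concerns two incompressible fluids which fill a porous medium and move under gravity. We take equal viscosities, normalize the densities to $0$ and $1$, and write $X=(x,y)\in\R^d\times\R$. The density, velocity and pressure obey
\begin{equation}\label{IPM}
\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \operatorname{div}v=0,\qquad v+\nabla P=-\rho\, e_{d+1}.
\end{equation}
In the stable regime the heavy fluid lies under a graph, $\rho=\mathbf 1_{\{y<f(t,x)\}}$. Once time is multiplied by a constant, \eqref{IPM} becomes the contour equation of C\'ordoba and Gancedo \cite{CG},
\begin{equation}\label{M}
\partial_tf=\mathrm{P.V.}\int_{\R^d}\frac{E_\alpha f}{\langle\Delta_\alpha f\rangle^{d+1}}\frac{d\alpha}{|\alpha|^d}.
\end{equation}
Here $\langle a\rangle=(1+|a|^2)^{1/2}$, $\hat\alpha=\alpha/|\alpha|$, and
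\[
\delta_\alpha f(x)=f(x+\alpha)-f(x),\qquad \Delta_\alpha f=\frac{\delta_\alpha f}{|\alpha|},\qquad E_\alpha f=\Delta_\alpha f-\hat\alpha\cdot\nabla f.
\]
The scaling $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$ preserves both \eqref{M} and the Lipschitz seminorm.

Equation \eqref{M} is locally well posed in subcritical Sobolev spaces \cite{CG,CGSV,Mat,NP,MP}. For critical Sobolev and Besov spaces see \cite{CL,GL,AN,AMW}, and for small corners see \cite{GGHP}. A smooth graph may turn over in finite time, as Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez showed \cite{CCFGL}. When $d=1$, the slope obeys a maximum principle if it is less than $1$ \cite{CCGS} or has one sign \cite{DLL}. Cameron obtained global classical solutions when $(\sup f_0')(\sup(-f_0'))<1$ for $d=1$ \cite{Cam1}, and when $\|\nabla f_0\|_{L^\infty}<5^{-1/2}$ for $d=2$ \cite{Cam2}.

For large Lipschitz data, Chen, Nguyen and Xu \cite{CNX} proved local well-posedness if $f_0=f_{0,1}+f_{0,2}\in L^2$, where $f_{0,2}$ is smooth and $\|\nabla f_{0,1}\|_{L^\infty}$ is small in terms of $\|\nabla f_0\|_{L^\infty}$. This covers $\dot C^1\cap L^2$. Xu, Cameron, Chen, Hu and Nguyen \cite{XCCHN} localized Cameron's condition for $d=1$. In all dimensions they allowed $\|\nabla f_{0,1}\|_{L^\infty}<\frac1{4(d+1)}$, with $f_{0,2}$ a mollification of $f_0$.

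Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} conjectured that the optimal theory should assume only a bounded slope. The introduction of \cite{CNX} also singles out local well-posedness for large Lipschitz data as unresolved. Our first result is that it fails, even for very weak solutions.

By a \emph{weak solution} of \eqref{IPM} on $[0,T]$ we mean a distributional solution such that $0\le\rho\le1$, $\rho$ is weak-$*$ continuous in time, and $\langle X\rangle^{-d-2}v\in L^1((0,T)\times\R^{d+1})$. Bounded solutions of \eqref{M} belong to this class: their velocity is a singular integral of a bounded function supported in a slab, so it is uniformly locally in $L^2$.

\begin{theorem}\label{thmA}
Let $d\ge1$. There exist $\eps_*,t_*>0$ and a compactly supported Lipschitz function $f_*$, smooth away from the origin, with the following property. Let $\|\nabla(f_0-f_*)\|_{L^\infty}\le\eps_*$, and let $(\rho,v)$ be any weak solution on $[0,T]$ with $\rho(0)=\mathbf 1_{\{y<f_0(x)\}}$. Then there is no $t\in(0,\min\{T,t_*\}]$ at which $\rho(t)$ is nonincreasing in $y$.

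In particular the interface is not a graph at any of these times, and \eqref{M} has no solution with datum $f_0$ on any time interval.
\end{theorem}

Some condition on the slope at small scales is therefore necessary. Ours is the following.

\begin{definition}\label{defadm}
Let $\cK\subset\R^d$ be compact and convex. If $d=1$, we call $\cK=[m,M]$ \emph{admissible} when, for all $m<s<M$,
\begin{equation}\label{adm1}
\frac1{s-m}+\frac2{M-s}>-\frac{2s}{1+s^2}\qquad\text{and}\qquad\frac2{s-m}+\frac1{M-s}>\frac{2s}{1+s^2}.
\end{equation}
If $d\ge2$, we call $\cK$ admissible when
\begin{equation}\label{admd}
1+(d+1)(\theta\cdot p)(\theta\cdot q)-d(\theta\cdot q)^2>0\qquad\text{for all }p,q\in\cK,\ |\theta|=1.
\end{equation}
\end{definition}

A \emph{classical solution} of \eqref{M} on $[0,T]$ is a pointwise solution in $C([0,T];C_0(\R^d))\cap C^1((0,T]\times\R^d)$ such that $\nabla f$ is bounded, and $\nabla^2f$ is bounded for $t\ge\tau$ whenever $\tau>0$. It is \emph{regular} if $t\nabla^2f$ is also bounded.

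\begin{theorem}\label{thmB}
Let $\fK$ be a family of admissible sets which is compact in the Hausdorff metric, and let $L=\max\{|p|:p\in\cK\in\fK\}$. There are $\sigma,c_1,A>0$, depending only on $d$ and $\fK$, for which the following holds. Let $f_0\in L^2(\R^d)\cap\dot W^{1,\infty}(\R^d)$ and $r_0\in(0,\infty]$. Suppose that for every ball $B$ of radius $r\le r_0$ there are $\cK\in\fK$ and a Lipschitz function $g$ with
\begin{equation}\label{hyp}
\nabla g\in\cK\ \text{ a.e. in }B,\qquad \|f_0-g\|_{L^\infty(B)}\le\sigma r.
\end{equation}
Then \eqref{M} has a classical solution on $[0,c_1r_0)$ with datum $f_0$, and
\[
\|f(t)\|_{L^2}\le\|f_0\|_{L^2},\qquad\|\nabla f(t)\|_{L^\infty}\le L+1,\qquad t\|\nabla^2f(t)\|_{L^\infty}\le A.
\]
\end{theorem}

The approximation in \eqref{hyp} is measured on $f_0$ rather than on $\nabla f_0$, and $\cK$ may change with the position and the scale. Let
\[
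L_*=2.9845\ldots\quad\text{be the largest root of}\quad 17L^6-141L^4-93L^2+1.
\]
We say that $h\in VMO$ if its mean oscillation on balls of radius $r$ tends to zero uniformly as $r\to0$.

\begin{corollary}\label{cor}
Let $f_0\in L^2(\R^d)\cap\dot W^{1,\infty}(\R^d)$.
\begin{enumerate}
\item[(i)] If $\nabla f_0$ takes its values in an admissible set $\cK$, there is a global regular solution, and $\nabla f$ stays in $\cK$. For $d=1$ this applies whenever $\|f_0'\|_{L^\infty}<L_*$.
\item[(ii)] Let $f_0=f_{0,1}+f_{0,2}$, where $\nabla f_{0,2}\in L^\infty\cap VMO$ and
\[
\|\nabla f_{0,1}\|_{L^\infty}<\tfrac32+\sqrt2\quad(d=1),\qquad\|\nabla f_{0,1}\|_{L^\infty}<\tfrac1{d+1}\quad(d\ge2).
\]
Then there is a local regular solution. If $f_{0,1}=0$, it is the only classical solution.
\item[(iii)] If $\|\nabla f_0\|_{BMO}$ is small in terms of $\|\nabla f_0\|_{L^\infty}$, there is a global regular solution.
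\end{enumerate}
\end{corollary}

For $d=1$, admissibility is exactly what the maximum principle requires, apart from the case of equality.

\begin{proposition}\label{sharp}
Suppose that one of the inequalities \eqref{adm1} is strictly reversed for some $s\in(m,M)$. This happens for $[-L,L]$ whenever $L>L_*$. Then there is $f_0\in C_c^\infty(\R)$ with $m\le f_0'\le M$ for which the slope of the solution leaves $[m,M]$ immediately.
\end{proposition}

Our uniqueness statement is the following.

\begin{proposition}\label{unique}
For each $N$ there is $K$ such that two classical solutions $f,\bar f$ with the same datum and with slopes at most $N$ coincide, provided one of the following holds for all small $t$:
\begin{enumerate}
\item[(i)] the oscillation of $\nabla\bar f(t)$ on each ball of radius $Kt$ is at most $1/K$;
\item[(ii)] each of $\nabla f(t)$ and $\nabla\bar f(t)$ maps every ball of radius $Kt$ into a convex set satisfying \eqref{admd}.
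\end{enumerate}
\end{proposition}

Finally, the best bound on the slope in the local theory is the threshold for global regularity.

\begin{theorem}\label{thmC}
For each $L>0$ there is a compactly supported $f_L$ with $\|\nabla f_L\|_{L^\infty}\le L$ and the following property. If $f_L$ has a regular solution on some time interval, then every $f_0\in L^2$ with $\|\nabla f_0\|_{L^\infty}\le L$ has a global regular solution.
\end{theorem}

Hence there is a critical slope $L_c(d)$. For $L<L_c(d)$, all $L^2$ data of slope at most $L$ have global regular solutions. For $L>L_c(d)$, one of them has no local regular solution. Theorem \ref{thmA} gives $L_c(d)<\infty$, and Corollary \ref{cor} gives $L_c(1)\ge L_*$ and $L_c(d)\ge(2d+1)^{-1/2}$.

\begin{remark}
We do not compute $L_c(d)$, and we prove uniqueness only under the conditions of Proposition \ref{unique}. For $d\ge2$, condition \eqref{admd} is the kernel positivity used in \cite{Cam2}, and we do not enlarge the ball found there. It is remarked in \cite{XCCHN} that the constant $\frac1{4(d+1)}$ can be raised to $5^{-1/2}$ when $d=2$. Corollary \ref{cor}(ii) does not contain that assertion.
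\end{remark}

Section \ref{sec2} proves a quantitative maximum principle and uses it to control the slope. Section \ref{sec3} bounds the second derivatives. Section \ref{sec4} completes the proof of Theorem \ref{thmB}, and Section \ref{sec5} treats uniqueness. Theorem \ref{thmA} is proved in Section \ref{sec6}, which is independent of the others, and Theorem \ref{thmC} in Section \ref{sec7}. The appendix contains examples of admissible sets and the proof of Proposition \ref{sharp}.

\subsection{Regularization}
A solution will be called \emph{smooth} if it belongs to $C_tH^{4d}\cap C^1_tH^{4d-1}$. It is then $C^{3,1/2}$ in space, and $\nabla f,\nabla^2f$ vanish at infinity, locally uniformly in time.

\begin{proposition}\label{local}
Each $f_0\in H^{4d}$ has a unique smooth solution on a maximal interval $[0,T^\star)$, and its $L^2$ norm does not increase. If $T^\star<\infty$, then $\|\nabla f(t)\|_{L^\infty}+\|\nabla^2f(t)\|_{L^\infty}$ is unbounded as $t\to T^\star$.
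\end{proposition}
\begin{proof}
Existence and uniqueness, for a time depending only on $\|f_0\|_{H^{4d}}$, are proved in \cite{NP}; see also \cite{Mat,MP}. Suppose that $\|g\|_{L^2}+\|\nabla g\|_{L^\infty}+\|\nabla^2g\|_{L^\infty}\le N$, and split $g$ into a mollification and a remainder. By \cite[Theorem 1.1, Propositions 1.5 and 3.1]{CNX}, the datum $g$ has a unique solution on an interval $[0,T(N)]$, with $L^2$ norm at most $\|g\|_{L^2}$ and $H^{4d}$ norm at most $C(N)t^{-C}$. If the last assertion were false, we could apply this to $g=f(t)$ with $t$ near $T^\star$. Then $f$ would be bounded in $H^{4d}$ up to $T^\star$, which is impossible.
\end{proof}

Let $\cK^\eta$ be the closed $\eta$-neighborhood of $\cK$. Admissibility passes to convex subsets and is an open condition. (In \eqref{adm1}, only points $s$ at distance at least $1$ from both endpoints matter.) So we may fix $\eta_0\in(0,1]$ such that $\cK^{2\eta_0}$ is admissible for all $\cK\in\fK$.

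Let $\phi_\nu$ be a standard mollifier supported in $B(0,\nu)$. We denote by $f^\nu$ the smooth solution which starts \emph{at time $\nu$} from $f_0*\phi_\nu$. We always take $\sigma\le\frac12$. Then \eqref{hyp} gives $\|\nabla f_0\|_{L^\infty}\le L+1$, so
\begin{equation}\label{init1}
\|\nabla^2f^\nu(\nu)\|_{L^\infty}\le C/\nu.
\end{equation}
If $\cK$ is the set attached by \eqref{hyp} to $B(x,r)$, integration by parts gives
\begin{equation}\label{init2}
\nabla f^\nu(\nu,x')\in\cK^{C\sigma r/\nu},\qquad\fint_{B(x',\ell)}\nabla f^\nu(\nu)\in\cK^{C\sigma r/\ell},
\end{equation}
whenever $x'$, respectively $B(x',\ell)$, lies in $B(x,r-\nu)$.

\subsection{Notations}
In Sections \ref{sec2} and \ref{sec3}, the constants $c,C>0$ depend only on $d$ and $\fK$ unless stated otherwise. Integrals in $\alpha$ are principal values, and matrices carry the Frobenius norm. We put
\[
\Gamma(s)=\langle s\rangle^{-d-1},\qquad k(s,q)=\partial_s\big[(s-q)\Gamma(s)\big]=\frac{1+(d+1)sq-ds^2}{\langle s\rangle^{d+3}},
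\]
and $k_\alpha=k(\Delta_\alpha f,\hat\alpha\cdot\nabla f)=\Gamma(\Delta_\alpha f)+\Gamma'(\Delta_\alpha f)E_\alpha f$. With $Z(x)=(x,f(x))$, define
\[
u(x)=(V(x),W(x))=\int\frac{Z(x+\alpha)-Z(x)}{|Z(x+\alpha)-Z(x)|^{d+1}}\,d\alpha\in\R^d\times\R.
\]
Then \eqref{M} reads $\partial_tf+V\cdot\nabla f=W$. For a unit vector $e$, differentiation of \eqref{M} gives
\begin{equation}\label{slopeeq}
(\partial_t+V\cdot\nabla)\partial_ef=\cR_ef:=\int k_\alpha\,\delta_\alpha\partial_ef\,\frac{d\alpha}{|\alpha|^{d+1}}.
\end{equation}
A \emph{trajectory} is a solution of $\dot Y=V(t,Y)$. We say that $S(K,\eta)$ holds at time $t$ if $\nabla f(t)$ maps each ball of radius $Kt$ into $\cK^\eta$ for some $\cK\in\fK$. For $\eta\le\eta_0$ this implies $|\nabla f|\le L+1$.

\section{A priori estimates}\label{sec2}
\subsection{Estimate of the velocity}
\begin{lemma}\label{vel}
If $f$ is bounded, $|\nabla f|\le L+1$ and $|\nabla^2f|\le Q$, then
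\[
|u(x)-u(x')|\le C\log(2+Q|x-x'|).
\]
\end{lemma}
\begin{proof}
Let $\xi=|x-x'|$, and use $z=x+\alpha$, respectively $z=x'+\alpha$, as the variable of integration. For $|z-x|\ge2\xi$ the two integrands differ by at most $C\xi|z-x|^{-d-1}$, which contributes $C$. The center of the principal value at infinity does not matter. On $|\alpha|\le\xi$, pair $\alpha$ with $-\alpha$ and use
\begin{equation}\label{sym}
|\Delta_\alpha f+\Delta_{-\alpha}f|\le C\min\{1,Q|\alpha|\}.
\end{equation}
This contributes $C\log(2+Q\xi)$. What remains lies in $\xi\le|\alpha|\le3\xi$ and contributes $C$.
\end{proof}

If $f$ is a solution and $Y$ is a trajectory, then $F(t,z)=\delta_zf(t,Y(t))$ satisfies
\begin{equation}\label{frame}
\partial_tF=W(Y+z)-W(Y)-\big(V(Y+z)-V(Y)\big)\cdot\nabla F.
\end{equation}
Hence $|\partial_tF|\le C\log(2+Q|z|)$.

\subsection{Estimate near a maximum of the slope}
Let $d=1$, $p=f'(x)$ and $s(\alpha)=\delta_\alpha f(x)/\alpha$. Then $\delta_\alpha f'=s-p+\alpha s'$. Integrating by parts in \eqref{slopeeq}, we recover the formula used in \cite{Cam1,XCCHN}:
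\begin{equation}\label{oned}
\cR_1f(x)=\int\Phi(s(\alpha))\frac{d\alpha}{\alpha^2},\qquad\Phi(s)=\frac{2(s-p)(1+ps)}{(1+s^2)^2}=\frac d{ds}\frac{(p-s)^2}{1+s^2}.
\end{equation}
The two boundary terms at $\alpha=0$ cancel. Those papers require $1+ps>0$, so that the integrand has a sign at a maximum of $f'$. We use instead that $s(\alpha)$ starts at $p$ and moves at a limited speed, so it must cross the region $\Phi<0$ before it reaches the region $\Phi>0$. For $m<s<p$ we have
\begin{equation}\label{id}
(s-m)\Phi(s)+\int_s^p\Phi=-\frac{(s-m)(p-s)^2}{1+s^2}\Big(\frac1{s-m}+\frac2{p-s}+\frac{2s}{1+s^2}\Big).
\end{equation}

\begin{lemma}\label{control}
Let $d=1$ and $[m,p]\subset\cK^{2\eta_0}$ with $\cK\in\fK$. Let $w\in C([0,R])$ satisfy $m\le w\le p=w(0)$, and put $s(\alpha)=\frac1\alpha\int_0^\alpha w$. Then
\[
\int_0^R\Phi(s(\alpha))\frac{d\alpha}{\alpha^2}\le-c\int_0^R(p-s(\alpha))\frac{d\alpha}{\alpha^2}.
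\]
\end{lemma}
\begin{proof}
For $0\le\kappa\le\frac12$ let
\[
\Phi_\kappa(s)=\Phi(s)+\frac{2\kappa(p-s)}{(1+s^2)^2}=\frac{2(s-p)(1+ps-\kappa)}{(1+s^2)^2}.
\]
It suffices to find a uniform $\kappa>0$ for which $\int_0^R\Phi_\kappa(s(\alpha))\alpha^{-2}d\alpha\le0$. If $1+pm\ge\kappa$, then $\Phi_\kappa\le0$ on $[m,p]$ and we are done.

Otherwise $m<s_0:=(\kappa-1)/p<0<p$. The function $\Phi_\kappa$ is positive on $[m,s_0)$ and nonpositive on $[s_0,p]$. Define
\[
\Psi_\kappa(s)=\min\{\Phi_\kappa(s),0\}+\max_{[s,p]}\Phi_\kappa\ \ge\ \Phi_\kappa(s).
\]
It is positive and nonincreasing on $[m,s_0)$, and it equals $\Phi_\kappa$ on $[s_0,p]$.

We claim that $\int_m^p\Psi_\kappa<0$ for all $\kappa$ below a uniform constant. By continuity and compactness, it is enough to treat $\kappa=0$ and $pm\le-1$. If $pm=-1$, then $\Psi_0=\Phi\le0$ and the claim is clear. If $pm<-1$, write $s=\tan\varphi$ and $p=\tan\varphi_0$. Then
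\[
\Phi=(1+p^2)\cos^2\varphi\,\sin2(\varphi-\varphi_0),
\]
which is log-concave in $\varphi$, hence unimodal, on $\{s<-1/p\}$. So $\Psi_0(s)=\Phi(\max\{s,s_*\})$, where $s_*$ maximizes $\Phi$ on $[m,p]$. Thus $\int_m^p\Psi_0$ is the left side of \eqref{id} at $s=s_*$. It is negative by \eqref{adm1} if $s_*>m$, and it equals $-(p-m)^2/(1+m^2)$ if $s_*=m$. This proves the claim.

Let $U(s)=\frac1{s-m}\int_m^s\Psi_\kappa$, so that $(s-m)U'=\Psi_\kappa-U$. Where $U>0$ we have $U'\le0$: for $s\le s_0$ because $\Psi_\kappa$ is nonincreasing, and for $s>s_0$ because $\Psi_\kappa\le0$. Since $\alpha s'=w-s\ge m-s$, on the set where $U(s(\alpha))>0$ we get
\[
-\alpha^2\frac d{d\alpha}\frac{U(s(\alpha))}{\alpha}=U-(w-s)U'\ge U+(s-m)U'=\Psi_\kappa\ge\Phi_\kappa.
\]
Where $U\le0$ we have $s>s_0$, hence $\Phi_\kappa\le0$. Therefore
\[
\frac{\Phi_\kappa(s(\alpha))}{\alpha^2}\le-\frac d{d\alpha}\frac{U_+(s(\alpha))}\alpha\qquad\text{a.e. in }(0,R).
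\]
By the claim, $U_+(s(\alpha))=0$ for small $\alpha$. Integration over $(0,R)$ finishes the proof.
\end{proof}

The next lemma is the only place in the existence proof where admissibility is used.

\begin{lemma}\label{touch}
Let $f\in H^{4d}$ satisfy $|\nabla f|\le L+1$ and $|\nabla^2f|\le Q$. Suppose that $\nabla f(B(x,R))\subset\cK^{\eta_0}$ for some $\cK\in\fK$, and that
\[
\delta_\alpha\partial_ef(x)\le\psi(\alpha):=b\cdot\alpha+\mu|\alpha|^2/R\quad\text{for }|\alpha|\le R,
\]
where $|b|\le\mu$ and $2\mu R\le\eta_0$. Then, for every ball $B\subset B(x,2\ell)$ of radius $\ell\le R/2$,
\[
\cR_ef(x)\le-\frac c\ell\Big(\partial_ef(x)-\fint_B\partial_ef\Big)+C\mu\log(2+QR)+\frac CR.
\]
\end{lemma}
\begin{proof}
We show that
\begin{equation}\label{diss}
\cR_ef(x)\le-c\int_{|\alpha|\le R}\big(\psi-\delta_\alpha\partial_ef\big)\frac{d\alpha}{|\alpha|^{d+1}}+C\mu\log(2+QR)+\frac CR.
\end{equation}
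The integrand is nonnegative, and $|\psi|\le4\mu\ell$ on $B-x$. So restricting the integral to $B-x$ gives the lemma. In both \eqref{slopeeq} and \eqref{oned}, the region $|\alpha|>R$ contributes at most $C/R$.

Let $d\ge2$. For $|\alpha|\le R$ we have $\Delta_\alpha f=\hat\alpha\cdot q$ with $q\in\cK^{\eta_0}$, so $k_\alpha\ge c$ by \eqref{admd}. Since $k(-s,-q)=k(s,q)$, \eqref{sym} gives $|k_\alpha-k_{-\alpha}|\le C\min\{1,Q|\alpha|\}$. Hence
\[
\int_{|\alpha|\le R}k_\alpha\psi\,\frac{d\alpha}{|\alpha|^{d+1}}\le C\mu\log(2+QR),
\]
and \eqref{diss} follows.

Let $d=1$. Replacing $f$ by $-f$ if necessary, take $e=1$. The function $w(\alpha)=f'(x+\alpha)-\psi(\alpha)$ satisfies $\min\cK^{2\eta_0}\le w\le p=w(0)$ on $[-R,R]$. Its running mean is $\tilde s=s-\bar\psi$, where $\bar\psi=b\alpha/2+\mu\alpha^2/(3R)$. Moreover
\[
\Phi(s)-\Phi(\tilde s)=\bar\psi\,\Big(\Phi'(p)+O\big(\min\{1,(Q+\mu)|\alpha|\}\big)\Big).
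\]
As $\mu R\le1$, replacing $s$ by $\tilde s$ in \eqref{oned} for $|\alpha|\le R$ costs at most $C\mu\log(2+QR)$. Now apply Lemma \ref{control} on each side of the origin, and use
\[
\int_0^R(p-\tilde s)\frac{d\alpha}{\alpha^2}=\frac12\int_0^R(p-w)\Big(\frac1{\alpha^2}-\frac1{R^2}\Big)d\alpha,\qquad p-w=\psi-\delta_\alpha f'.
\]
This gives \eqref{diss}.
\end{proof}

\subsection{Estimate of the Lipschitz norm}
Hypothesis \eqref{hyp} controls averages of the slope at time $t$ over lengths much larger than $t$. Dissipation then pulls the pointwise slope towards these averages.

\begin{proposition}\label{range}
Let $A\ge1$ and $0<\eta\le\eta_0$. There is $K_0\ge1$ such that for every $K\ge K_0$ there are $\sigma,c_1>0$ with the following property. Assume \eqref{hyp}, and let $\nu\le T\le c_1r_0$. If $f=f^\nu$ satisfies $S(K,\eta)$ and $|\nabla^2f|\le A/t$ on $[\nu,T]$, then it satisfies $S(2K,\eta/2)$ on $[\nu,T]$.
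\end{proposition}
\begin{proof}
Here $C$ may also depend on $A$. Let $Y$ be a trajectory, and let $\ell=K_1t$. By \eqref{frame} and the divergence theorem,
\begin{equation}\label{avg}
\Big|\fint_{B(Y(t),\ell)}\nabla f(t)-\fint_{B(Y(\nu),\ell)}\nabla f(\nu)\Big|\le\frac C\ell\int_0^t\log\Big(2+\frac\ell s\Big)ds\le\frac\eta{16},
\end{equation}
once $K_1\ge1$ is fixed large enough. Put $\beta=c/K_1$, with $c$ from Lemma \ref{touch}, and $\Lambda=2L+2$. Fix $K_2\ge1$ with $\Lambda K_2^{-\beta}\le\eta/8$. We shall choose, in this order, $K_0\ge2K_1$ large, $K_3$ large in terms of $K$, and $\sigma$ small. We set $c_1=1/(4K_3)$.

Fix $t_0\in[\nu,T]$ and $x_0\in\R^d$. Let $R_0=K_3t_0$ and $\tau=\max\{\nu,t_0/K_2\}$. Let $Y_0$ be a trajectory with $Y_0(t_0)=x_0$, and let $\cK$ be the set attached by \eqref{hyp} to $B(Y_0(\nu),4R_0)$. For small $\sigma$, \eqref{init2} gives two facts inside $B(Y_0(\nu),3R_0)$:
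\begin{itemize}
\item averages of $\nabla f(\nu)$ over balls of radius at least $t_0/K_2$ lie in $\cK^{\eta/16}$;
\item if $\tau=\nu$, the values of $\nabla f(\nu)$ lie in $\cK^{\eta/16}$.
\end{itemize}

For a unit vector $e$, let $h=\max_{p\in\cK}p\cdot e$ and
\[
\Theta(t,x)=h+\frac\eta4+a(t)+\Lambda\frac{|x-Y_0(t)|^2}{R_0^2},\qquad a(t)=\Lambda\Big(\frac{t_0}{K_2t}\Big)^\beta.
\]
We claim that $\partial_ef<\Theta$ on $[\tau,t_0]\times\R^d$. Since $\partial_ef-h<\Lambda$, this holds where $|x-Y_0(t)|\ge R_0$. It also holds at $t=\tau$, because either $a(\tau)=\Lambda$ or $\tau=\nu$.

Suppose that $(t,x)$ is a point of first contact, and let $Y$ be a trajectory through it. By Lemma \ref{vel}, $|Y-Y_0|\le2R_0$ on $[\nu,t]$ as soon as $Ct_0\log(2+K_3)<R_0$. Thus $B(Y(\nu),\ell)\subset B(Y_0(\nu),3R_0)$, and \eqref{avg} yields
\[
\partial_ef(t,x)-\fint_{B(x,\ell)}\partial_ef(t)\ge a(t)+\frac\eta8.
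\]
Lemma \ref{touch} applies with $R=Kt$ and $\mu=2\Lambda/R_0$, provided $4\Lambda K/K_3\le\eta_0$. We use Lemma \ref{vel} for $V(x)-V(Y_0)$, together with $ta'=-\beta a$ and $R_0/t\ge K_3\ge K$. At the contact point this gives
\[
0\le t(\partial_t+V\cdot\nabla)(\partial_ef-\Theta)\le-\beta\Big(a+\frac\eta8\Big)+\beta a+\frac CK+\frac{C\log(2+K_3)}{K_3}.
\]
The right side is negative if $K_0$ and $K_3$ are large. This proves the claim.

On $B(x_0,2Kt_0)$ we obtain
\[
\partial_ef(t_0)\le h+\frac\eta4+\frac\eta8+\frac{4\Lambda K^2}{K_3^2}\le h+\frac\eta2
\]
for large $K_3$. Since $e$ is arbitrary and $\cK$ does not depend on $e$, the proposition follows.
\end{proof}

\section{Improving the regularity}\label{sec3}
We first show that a small oscillation of the slope prevents growth of the second derivatives. This is the nonlinear lower bound of Constantin and Vicol \cite{CV}, which was applied to the Muskat equation with $d=1$ in \cite{CGSV}.

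\begin{lemma}\label{hess}
There is $\eps=\eps(d,L)>0$ with the following property. Let $f$ be a smooth solution. Suppose that, at some time, $|\nabla f|\le L+1$, that $|\nabla^2f|$ attains its maximum $Q>0$ at $x$, and that $|\delta_\alpha\nabla f(x)|\le\eps$ for $|\alpha|\le1/Q$. Then $\partial_t|\nabla^2f|(x)\le-Q^2$.
\end{lemma}
\begin{proof}
Let $H=\nabla^2f$ and $D=\int_{|\alpha|\le1/Q}|\delta_\alpha H(x)|^2|\alpha|^{-d-1}d\alpha$. Differentiating \eqref{M} twice, we find
\[
(\partial_t+V\cdot\nabla)H=\int k_\alpha\,\delta_\alpha H\frac{d\alpha}{|\alpha|^{d+1}}+\mathcal E,
\]
where
\[
|\mathcal E|\le C\int\big(|E_\alpha\nabla f||\Delta_\alpha\nabla f|+|E_\alpha f||\Delta_\alpha\nabla f|^2\big)\frac{d\alpha}{|\alpha|^d}.
\]
We have $|\Delta_\alpha\nabla f|\le\min\{Q,C/|\alpha|\}$, $|E_\alpha f|\le\min\{C,Q|\alpha|\}$, and
\[
|E_\alpha\nabla f|\le\int_0^1|\delta_{\lambda\alpha}H|\,d\lambda\le2Q.
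\]
Splitting at $|\alpha|=1/Q$ and using the Cauchy--Schwarz inequality, we get
\[
|\mathcal E|\le CQ^2+CQ\int_{|\alpha|\le1/Q}|\delta_\alpha H|\frac{d\alpha}{|\alpha|^d}\le CQ^2+C\sqrt{QD}.
\]
At the maximum, $\nabla|H|^2=0$ and $H:\delta_\alpha H\le-\frac12|\delta_\alpha H|^2$. For $|\alpha|\le1/Q$ we have $|E_\alpha f|\le\eps$, so $k_\alpha\ge c$ if $\eps$ is small. Therefore
\[
Q\,\partial_t|H|\le-cD+CQ^3+CQ\sqrt{QD}\le-\frac c2D+CQ^3.
\]
Let $\ell=2d\eps/Q\le1/Q$. The divergence theorem gives $|\fint_{B(x,\ell)}H|\le d\eps/\ell=Q/2$. So the mean of $|\delta_\alpha H|$ over $|\alpha|\le\ell$ is at least $Q/2$, and $D\ge cQ^3/\eps$. It remains to take $\eps$ small.
\end{proof}

To produce the small oscillation we use the method of Kiselev, Nazarov and Volberg \cite{KNV}, with a modulus depending on $|x-x'|/t$ as in \cite{Cam1}. Our modulus does not vanish at the origin. This allows us to estimate the two points separately by Lemma \ref{touch}.

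\begin{proposition}\label{reg}
There is $A=A(d,\fK)\ge1$ such that, if \eqref{hyp} holds and $f=f^\nu$ satisfies $S(1,\eta_0)$ on $[\nu,T]$, then $|\nabla^2f|\le A/t$ on $[\nu,T]$.
\end{proposition}
\begin{proof}
Take $\eps$ from Lemma \ref{hess}. We choose $K_1\ge2$ large, and then $0<\gamma\le\eps/2$ small. Let
\[
\Omega(z)=\frac\eps2+\gamma\log\log(3+z).
\]
Fix $z_*\ge1$ with $\Omega(z_*)>2L+2$, and put $A=K_1z_*$ and $\omega(t,\xi)=\Omega(A\xi/t)$. We prove that
\begin{equation}\label{two}
|\nabla^2f(t,x)|<A/t,\qquad|\nabla f(t,x)-\nabla f(t,x')|<\omega(t,|x-x'|).
\end{equation}
The second inequality can fail only if $|x-x'|<t/K_1$ and its left side is at least $\eps/2$. By \eqref{init1}, both inequalities hold at $t=\nu$ when $K_1$ is large. Suppose that they do not hold on all of $[\nu,T]$. Since $\nabla f$ and $\nabla^2f$ vanish at infinity, there is a first time $t>\nu$ at which equality is attained in one of them.

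If $|\nabla^2f(t,x)|=A/t$, then Lemma \ref{hess} applies, because $\Omega(1)\le\eps$. It gives $\partial_t|\nabla^2f|\le-A^2/t^2<-A/t^2$, a contradiction.

Otherwise $\partial_ef(x)-\partial_ef(x')=\omega(t,\xi)$ for some unit vector $e$, with $0<\xi=|x-x'|<t/K_1$. Write $\theta=(x-x')/\xi$, $z=A\xi/t$ and $\omega'=\partial_\xi\omega$. Then
\begin{equation}\label{omega}
\xi\omega'=-t\,\partial_t\omega=z\Omega'(z)\le\frac\gamma{\log(3+z)}.
\end{equation}
Since $\omega$ is increasing and concave in $\xi$,
\[
\delta_\alpha\partial_ef(x)\le\omega'\big(|x-x'+\alpha|-\xi\big)\le\omega'\Big(\theta\cdot\alpha+\frac{|\alpha|^2}{2\xi}\Big).
\]
The same holds for $\partial_{-e}f$ at $x'$, with $-\theta$ in place of $\theta$. In particular $\nabla\partial_ef(x)=\nabla\partial_ef(x')=\omega'\theta$.

Apply Lemma \ref{touch} at both points with
\[
R=K_1\xi\le t,\qquad\mu=K_1\omega',\qquad Q=A/t,\qquad\ell=\xi,\qquad B=B(x,\xi).
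\]
This is allowed if $2K_1^2\gamma\le\eta_0$. When the two estimates are added, the averages over $B$ cancel:
\[
\cR_ef(x)+\cR_{-e}f(x')\le-\frac{c\,\omega}\xi+CK_1\omega'\log(2+K_1z)+\frac C{K_1\xi}.
\]
By Lemma \ref{vel}, the transport terms in \eqref{slopeeq} contribute at most $C\omega'\log(2+z)$. Using \eqref{omega} and $\omega\ge\eps/2$, we arrive at
\[
0\le\xi\,\partial_t\big(\partial_ef(x)-\partial_ef(x')-\omega\big)\le-\frac{c\eps}2+\frac C{K_1}+C\gamma K_1(1+\log K_1).
\]
The right side is negative for our choice of $K_1$ and $\gamma$. This proves \eqref{two}.
\end{proof}

\section{Completion of the proof of Theorem \ref{thmB}}\label{sec4}
\begin{lemma}\label{time}
A classical solution with $|f|,|\nabla f|\le N$ satisfies
\[
\|f(t)-f(s)\|_{L^\infty}\le C(N)|t-s|^{1/2}.
\]
\end{lemma}
\begin{proof}
For $0<\ell\le1$ and $t\ge s$, compare $f$ with
\[
f(s,x_0)+N\ell+\frac{N|x-x_0|^2}\ell+\frac{C_0(t-s)}\ell.
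\]
This function lies strictly above $f$ at time $s$. At a first contact, $E_\alpha f\le N|\alpha|/\ell$, so the region $|\alpha|\le1$ contributes at most $C/\ell$ to \eqref{M}. The region $|\alpha|>1$ contributes at most $C$, since there $|\Gamma(\Delta_\alpha f)-1|\le C|\Delta_\alpha f|\le C/|\alpha|$. Hence there is no contact if $C_0$ is large. Apply the same argument to $-f$, and take $\ell=(t-s)^{1/2}$. The case $t-s>1$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $A$ from Proposition \ref{reg}. Fix $\eta\le\eta_0$ and $K\ge K_0$, and take $\sigma,c_1$ from Proposition \ref{range}. After decreasing $\sigma$ and $c_1$, \eqref{init2} shows that $S(K,\eta)$ holds at $t=\nu$ whenever $\nu<c_1r_0$.

Consider the times $T<c_1r_0$ in the interval of existence of $f^\nu$ such that $S(K,\eta)$ holds on $[\nu,T]$. This set is relatively closed, because $\fK$ is compact. For such a $T$, Proposition \ref{reg} gives $|\nabla^2f^\nu|\le A/t$, and then Proposition \ref{range} gives $S(2K,\eta/2)$ on $[\nu,T]$. So the set is also relatively open. By Proposition \ref{local}, $f^\nu$ exists on $[\nu,c_1r_0)$ and satisfies there
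\begin{equation}\label{final}
S(K,\eta),\qquad|\nabla^2f^\nu|\le A/t,\qquad\|f^\nu(t)\|_{L^2}\le\|f_0\|_{L^2}.
\end{equation}

The $L^2$ and Lipschitz bounds give a uniform bound on $\|f^\nu\|_{L^\infty}$. By Lemma \ref{time}, a subsequence converges locally uniformly as $\nu\to0$. The limit $f$ belongs to $C([0,c_1r_0);C_0)$ and has datum $f_0$. For $t>0$, the gradients also converge locally uniformly, by interpolation.

The integrand of \eqref{M} is $O(t^{-1}|\alpha|^{1-d})$ near the origin. After the odd term $-\hat\alpha\cdot\nabla f\,|\alpha|^{-d}$ is removed, it is $O(|\alpha|^{-d-1})$ at infinity. So the right side of \eqref{M} converges locally uniformly for $t>0$. Thus $f$ is a classical solution, and it inherits \eqref{final}.
\end{proof}

The functions $f^\nu$ do not depend on $\eta$ or $K$. Therefore, if for every $\sigma$ hypothesis \eqref{hyp} holds with some $r_0(\sigma)$, the limit satisfies $S(K,\eta)$ on an initial time interval for every $K$ and $\eta$. If $r_0(\sigma)=\infty$ for every $\sigma$, it does so for all times.

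\begin{proof}[Proof of Corollary \ref{cor}]
For (i), take $\fK=\{\cK\}$, $g=f_0$ and $r_0=\infty$, and let $\eta\to0$. The statement about $L_*$ follows from Lemma \ref{ex}.

For (ii), Poincar\'e's inequality and the Lipschitz bound show that, on balls of radius $r$, the function $f_{0,2}$ is uniformly $o(r)$-close to an affine function of slope at most $\|\nabla f_{0,2}\|_{L^\infty}$. Let $\fK$ consist of the closed balls of radius $\|\nabla f_{0,1}\|_{L^\infty}$ whose centers satisfy $|p|\le\|\nabla f_{0,2}\|_{L^\infty}$. They are admissible by Lemma \ref{ex}, and \eqref{hyp} holds for every $\sigma$ with some $r_0(\sigma)$. If $f_{0,1}=0$, these sets are points. The observation above then gives hypothesis (i) of Proposition \ref{unique} for every $K$, and uniqueness follows.

For (iii), the same affine approximation gives \eqref{hyp} with $r_0=\infty$ and a family of points.
\end{proof}

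\section{Uniqueness}\label{sec5}
We adapt the argument of \cite[Proposition 1.5]{CNX}.

\begin{proof}[Proof of Proposition \ref{unique}]
Let $w=f-\bar f$. Suppose that $w(t,x)=\|w(t)\|_{L^\infty}$; the case of a negative minimum is symmetric. At this point $\nabla f=\nabla\bar f$ and $\Delta_\alpha w\le0$. Hence $\partial_tw=\int J_\alpha|\alpha|^{-d}d\alpha$, where
\[
J_\alpha=\Delta_\alpha w\,\Gamma(\Delta_\alpha f)+E_\alpha\bar f\,\big(\Gamma(\Delta_\alpha f)-\Gamma(\Delta_\alpha\bar f)\big)=\int_{\Delta_\alpha\bar f}^{\Delta_\alpha f}k(s,\hat\alpha\cdot\nabla f)\,ds.
\]
We always have $|J_\alpha|\le C(N)|\Delta_\alpha w|$. For small $t$ and $|\alpha|\le Kt$, we also have $J_\alpha\le0$. In case (i) this follows from the first expression, since $|E_\alpha\bar f|\le1/K$ and $K$ is large. In case (ii) it follows from the second, since the numerator of $k$ is concave in $s$ and positive at both endpoints. Thus
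\[
\partial_tw(t,x)\le\frac{C(N)}{Kt}\|w(t)\|_{L^\infty}.
\]
Choose $K>3C(N)$. Comparison with multiples of $t^{1/3}$, followed by Lemma \ref{time}, gives
\[
\|w(t)\|_{L^\infty}\le(t/\tau)^{1/3}\|w(\tau)\|_{L^\infty}\le Ct^{1/3}\tau^{1/6}
\]
for $0<\tau<t$ and $t$ small. Letting $\tau\to0$, we get $w=0$ for small times. At later times $\nabla^2\bar f$ is bounded, so $J_\alpha\le0$ on a fixed ball. The same argument then gives $\partial_tw\le C\|w\|_{L^\infty}$ at a maximum, and $w$ remains zero.
\end{proof}

\section{Nonexistence}\label{sec6}
As in \cite{CCFGL}, turning is caused by a horizontal shear at a vertical piece of the interface. In that paper it is detected along an analytic solution. We detect it with a single test function, so no regularity or uniqueness is needed. In this section $B_R$ is the ball of radius $R$ about the origin of $\R^{d+1}$.

Fix $\chi\in C_c^\infty(B_1)$ with integral $1$. For $\rho\in L^\infty$, let $\cV\rho$ be the vector field $v$ such that
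\[
\operatorname{div}v=0,\qquad v+\rho e_{d+1}\text{ is a gradient},\qquad\langle X\rangle^{-d-2}v\in L^1,\qquad\int v\chi=0.
\]
It exists because the Leray projection maps $L^\infty$ to $BMO$. It is unique because a harmonic function with this integrability is constant. Split $\rho$ into its parts inside and outside $B_R$. Use the $L^2$ bound for the first part, and the bound $C|X|^{-d-2}$ on the gradient of the kernel for the second. This gives
\begin{equation}\label{CZ}
\|\cV\rho\|_{L^2(B_1)}\le C\|\rho\|_{L^2(B_R)}+C/R\qquad\text{for }|\rho|\le1,\ R\ge2.
\end{equation}

Let $\rho_*=\mathbf 1_{\{y<G(x)\}}$, where
\[
G(x)=\begin{cases}\phantom{-}2&\text{if }x_1<-1\text{ or }0<x_1<1,\\-2&\text{if }-1<x_1<0\text{ or }x_1>1.\end{cases}
\]

\begin{lemma}\label{turn}
There are $R\ge2$ and $\eps_0,t_*,C_*>0$ with the following property. If a weak solution on $[0,T]$ satisfies $\|\rho(0)-\rho_*\|_{L^1(B_R)}\le\eps\le\eps_0$, then $\rho(t)$ is not nonincreasing in $y$ for any $t$ with $C_*\eps<t\le\min\{T,t_*\}$.
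\end{lemma}
\begin{proof}
\emph{Step 1: the shear.} Up to a constant, $\cV\rho_*=(\partial_y\psi,0,\dots,0,-\partial_1\psi)$, where $\psi(x_1,y)$ is the logarithmic potential solving
\[
\Delta\psi=\partial_1\rho_*=(\delta_0-\delta_1-\delta_{-1})(x_1)\,\mathbf 1_{\{|y|<2\}}.
\]
Here $\delta_j$ is the Dirac mass at $j$. With $\iota_0=1$ and $\iota_{\pm1}=-1$, the first component is
\[
v_1=\frac1{4\pi}\sum_{j=-1}^1\iota_j\log\frac{(x_1-j)^2+(y+2)^2}{(x_1-j)^2+(y-2)^2}.
\]
It is smooth near the origin, and
\[
\partial_yv_1(0)=\frac1{2\pi}\sum_{j=-1}^1\frac{4\iota_j}{j^2+4}=-\frac3{10\pi}.
\]
Choose $0\le\zeta\in C_c^\infty(B_1)$ with $\zeta(0)>0$, supported where $\partial_yv_1<0$. Define
\[
\mathcal J(\rho)=\int\rho\,\cV\rho\cdot\nabla\partial_y\zeta\,dX.
\]
In $B_1$ we have $\rho_*=\mathbf 1_{\{x_1>0\}}$. Hence $\int\rho_*\partial_y\zeta=0$, and
\[
\mathcal J(\rho_*)=-\int_{\{x_1=0\}}v_1\,\partial_y\zeta=\int_{\{x_1=0\}}\zeta\,\partial_yv_1=:-2\gamma<0.
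\]
For $0\le\rho\le1$, \eqref{CZ} gives $|\mathcal J(\rho)-\mathcal J(\rho_*)|\le C\|\rho-\rho_*\|_{L^1(B_R)}^{1/2}+C/R$. So we may fix $R$, and then $\eps_0$, such that
\begin{equation}\label{Jneg}
\|\rho-\rho_*\|_{L^1(B_R)}\le3\eps_0\quad\Longrightarrow\quad\mathcal J(\rho)\le-\gamma.
\end{equation}

\emph{Step 2: a moving frame.} For a weak solution, $v(t)-\cV\rho(t)$ is constant in space for almost every $t$. In particular $v(t)$ is bounded in $BMO$. The right side of
\[
\dot Y(t)=\int v(t,Y(t)+X)\chi(X)\,dX,\qquad Y(0)=0,
\]
is therefore uniformly Lipschitz in $Y$, and it is integrable in $t$ at $Y=0$. So this equation has an absolutely continuous solution. The density $\tilde\rho(t,X)=\rho(t,Y(t)+X)$ is transported by $v(t,Y+X)-\dot Y$, which equals $\cV\tilde\rho$. Thus, for each $\varphi\in C_c^\infty$,
\begin{equation}\label{weak}
\frac d{dt}\int\tilde\rho\,\varphi=\int\tilde\rho\,\cV\tilde\rho\cdot\nabla\varphi.
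\end{equation}
The right side is bounded by a constant $C_\varphi$ which depends only on $\varphi$.

\emph{Step 3: the density stays close to $\rho_*$.} Since $\rho_*$ takes only the values $0$ and $1$, we have $|\tilde\rho-\rho_*|=(\tilde\rho-\rho_*)(1-2\rho_*)$. Fix $\varphi\in C_c^\infty(B_R)$ with $|\varphi|\le1$ and $\|\varphi-(1-2\rho_*)\|_{L^1(B_R)}\le\eps_0$. By \eqref{weak},
\[
\|\tilde\rho(t)-\rho_*\|_{L^1(B_R)}\le\eps_0+\int(\tilde\rho(t)-\rho_*)\varphi\le2\eps_0+C_\varphi t.
\]
This is at most $3\eps_0$ for $t\le t_*:=\eps_0/C_\varphi$.

\emph{Step 4: loss of monotonicity.} Use \eqref{weak} with the test function $\partial_y\zeta$, together with \eqref{Jneg}. For $t\le\min\{T,t_*\}$ we obtain
\[
\int\tilde\rho(t)\,\partial_y\zeta\le\eps\|\partial_y\zeta\|_{L^\infty}-\gamma t.
\]
If $\rho(t)$ is nonincreasing in $y$, the left side is nonnegative. So the lemma holds with $C_*=\|\partial_y\zeta\|_{L^\infty}/\gamma$.
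\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $0<\eps\le\eps_0$ with $C_*\eps\le t_*/8$. Choose $g\in C_c^\infty(\{|x|<2R\})$ with $\int_{|x|<R}|g-G|\le\eps/2$, and define
\[
f_*(x)=\sum_{j\ge0}8^{-j}g(8^jx-3Re_1).
\]
The $j$-th term is supported in $R<8^j|x|<5R$, so the supports are disjoint. Hence $f_*$ is compactly supported and smooth away from the origin, and $\|\nabla f_*\|_{L^\infty}=\|\nabla g\|_{L^\infty}$.

Let $f_0=f_*+h$ with $\|\nabla h\|_{L^\infty}\le\eps_*$. Put $x_j=3R\,8^{-j}e_1$ and $X_j=(x_j,h(x_j))$. The pair $(\rho,v)(8^{-j}t,X_j+8^{-j}X)$ is again a weak solution. Over $|x|<R$, its initial interface is the graph of a function within $\eps_*R$ of $g$. If $\eps_*$ is small, its initial density is therefore within $\eps$ of $\rho_*$ in $L^1(B_R)$, for every $j$.

By Lemma \ref{turn}, $\rho(t)$ is not nonincreasing in $y$ when $t\le T$ and $8^{-j-1}t_*<t\le8^{-j}t_*$. These intervals cover $(0,t_*]$.
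\end{proof}

\section{The critical slope}\label{sec7}
\begin{proof}[Proof of Theorem \ref{thmC}]
Choose $g_j\in C_c^\infty$ with $|\nabla g_j|\le L$, such that every $L$-Lipschitz function is the locally uniform limit of a subsequence. This is possible by truncating between $\pm(C-L|x|)_+$ and mollifying. Let $x_j=2^{-j}e_1$. Take $\lambda_j>0$ so small that the ball $\{|x|<2^{-j-2}/\lambda_j\}$ contains both $\operatorname{supp}g_j$ and $\{|x|\le j\}$. Define
\[
f_L(x)=\sum_{j\ge1}\lambda_jg_j\Big(\frac{x-x_j}{\lambda_j}\Big).
\]
The terms have disjoint supports, so $|\nabla f_L|\le L$.

Suppose that $f_L$ has a solution $f$ with $|\nabla f|\le A$ and $t|\nabla^2f|\le A$. Let $g$ be any smooth solution whose datum $g_0$ has slope at most $L$. We show that $g$ obeys the same two bounds. By Proposition \ref{local}, $g$ is then global. The theorem follows by mollifying $f_0$ and passing to the limit as in Section \ref{sec4}.

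\emph{Step 1: blow-up.} Along a subsequence, the data of $f^j=\lambda_j^{-1}f(\lambda_jt,x_j+\lambda_jx)$ converge locally uniformly to $g_0$. The field $V$ of $f^j$ is $O_j(\log(2+1/t))$, so it has a trajectory $Y_j$ with $Y_j(0)=0$. By \eqref{frame} and Lemma \ref{vel}, the functions $F^j(t,z)=\delta_zf^j(t,Y_j(t))$ satisfy $|\partial_tF^j|\le C\log(2+|z|/t)$ uniformly in $j$. A further subsequence converges locally uniformly to a function $F$ with
\[
|\nabla F|\le A,\qquad t|\nabla^2F|\le A,\qquad|F(t,z)-\delta_zg_0(0)|\le Ct\log(2+|z|/t).
\]
The integrals for $u(z)-u(0)$ in the proof of Lemma \ref{vel} converge uniformly in $j$. Hence $F$ satisfies \eqref{frame} with $Y=0$ and with its own velocity $u[F]$.

Since $F$ grows at most logarithmically, the principal value defining $u[F]$ converges, and $|u[F](t,0)|\le C\log(2+1/t)$ on bounded time intervals. Put
\[
(Y(t),h(t))=(0,g_0(0))+\int_0^tu[F](s,0)\,ds,\qquad\tilde f(t,x)=F(t,x-Y(t))+h(t).
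\]
Then $\tilde f$ solves \eqref{M} with datum $g_0$, obeys the two bounds, and grows at most logarithmically in $x$.

\emph{Step 2: $\tilde f=g$.} We work on a compact interval of existence of $g$. Let $w=\tilde f-g$ and $\Theta=\eps e^{\Lambda t}\langle x\rangle^{1/2}$. Suppose that $|w|$ first reaches $\Theta$ at $(t,x)$, say with $w=\Theta$. There $\nabla w=\nabla\Theta$, $|\nabla\Theta|\le\Theta$, and $E_\alpha w\le C\Theta|\alpha|$ for $|\alpha|\le1$. Write $\partial_tw=\int J_\alpha|\alpha|^{-d}d\alpha$, where
\begin{align*}
J_\alpha&=E_\alpha w\,\Gamma(\Delta_\alpha\tilde f)+E_\alpha g\,\big(\Gamma(\Delta_\alpha\tilde f)-\Gamma(\Delta_\alpha g)\big)\\
&=E_\alpha w\,\Gamma(\Delta_\alpha g)+E_\alpha\tilde f\,\big(\Gamma(\Delta_\alpha\tilde f)-\Gamma(\Delta_\alpha g)\big).
\end{align*}
We have $|E_\alpha g|\le C|\alpha|$ and $|\Delta_\alpha w|\le|E_\alpha w|+\Theta$. So, for $|\alpha|\le r$ with $r$ small and fixed, the first line gives $J_\alpha\le C\Theta|\alpha|$. For $|\alpha|>r$, the second line gives
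\[
J_\alpha=-\hat\alpha\cdot\nabla\Theta\,\Gamma(\Delta_\alpha g)+O(|\Delta_\alpha w|),\qquad|\delta_\alpha w|\le C\Theta\langle\alpha\rangle^{1/2}.
\]
As $g$ is bounded, the principal value of the first term is $O(\Theta)$. Altogether $\partial_tw\le C\Theta$, with $C$ independent of $\eps$ and $\Lambda$. This is a contradiction when $\Lambda>C$. Letting $\eps\to0$ gives $w=0$.
\end{proof}

\section{Appendix}
\begin{lemma}\label{ex}
Let $d=1$. An interval $[m,M]$ is admissible if $-mM<1$, or if $M-m<3+2\sqrt2$. The interval $[-L,L]$ is admissible exactly when $L<L_*$, and for $L>L_*$ the first inequality in \eqref{adm1} is strictly reversed somewhere.

Let $d\ge2$. Compact convex sets of diameter less than $\frac2{d+1}$ are admissible. So are closed balls about the origin of radius less than $(2d+1)^{-1/2}$.
\end{lemma}
\begin{proof}
Let $d=1$. The first inequality in \eqref{adm1} is equivalent to
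\begin{equation}\label{poly}
(1+s^2)(M-s)+2(s-m)(1+Ms)>0,
\end{equation}
and the second is its mirror image. If $-mM<1$, then $1+Ms>0$ and \eqref{poly} holds. By the Cauchy--Schwarz inequality, the left sides in \eqref{adm1} are at least $(1+\sqrt2)^2/(M-m)$, while the right sides are at most $1$. This gives the second criterion.

For $[-L,L]$ we may assume $L\ge1$. With $s=-t$, the left side of \eqref{poly} is
\[
P(t)=t^3+3Lt^2-(2L^2+1)t+3L.
\]
It is positive for $-L<t\le0$ and for $t\ge L$. By Descartes' rule it has exactly one negative root. So $[-L,L]$ is admissible exactly when the discriminant of $P$ is negative, and $P$ takes negative values in $(0,L)$ when the discriminant is positive. The discriminant equals $4(17L^6-141L^4-93L^2+1)$. On $[1,\infty)$ it is negative for $L<L_*$ and positive for $L>L_*$.

Let $d\ge2$, and put $s=\theta\cdot q$ and $s'=\theta\cdot p$. The left side of \eqref{admd} is $1+s^2-(d+1)s(s-s')$. It is positive if $|s-s'|<\frac2{d+1}$. It is at least $1-(2d+1)L^2$ if $|s|,|s'|\le L$.
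\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
By symmetry, assume that the first inequality is strictly reversed at $s$. By \eqref{poly}, $1+Ms<0$, so $s<0<M$. Put $a=(M-m)/(s-m)>1$. Let $g$ be the odd Lipschitz function with
\[
g'=M\ \text{ on }(0,1),\qquad g'=m\ \text{ on }(1,a),\qquad g'=s\ \text{ on }(a,\infty).
\]
The secant slope $g(\alpha)/\alpha$ equals $M$, $m+(M-m)/\alpha$ and $s$ on these three intervals. By \eqref{oned} and \eqref{id} with $p=M$,
\[
\cR_1g(0)=\frac2{M-m}\Big(\int_s^M\Phi+(s-m)\Phi(s)\Big)>0.
\]
For $|x|>R$, bring $g$ back to zero with slope $M$, and extend it by zero. This changes $\cR_1g(0)$ by $O(1/R)$. Then mollify at a small scale. We obtain $f_0\in C_c^\infty$ with $m\le f_0'\le M$, with $f_0'=M$ near $0$, and with $\cR_1f_0(0)>0$. By \eqref{slopeeq}, $\partial_t\partial_xf(0,0)>0$. Hence $\partial_xf(t,0)>M$ for all small $t>0$.
\end{proof}

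\end{document}
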